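# Bougerol's identity and Lévy's theorem for every real semisimple Lie group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Bougerol identity for every real form of a complex semisimple Lie group, the classical identity being the case of $SL_2(\mathbb R)$. For $SL_n(\mathbb R)$ we find the closed-form joint density of $n(n-1)/2$ iterated exponential Brownian functionals, and identify their law with that of the Stokes matrix of a Gaussian antisymmetric matrix. The scaling limit is a path-transformation theorem for every real form. It contains both Lévy's $M-B$ theorem and Pitman's $2M-B$ theorem.

## 1. Introduction and results

Let $B,\beta$ be independent Brownian motions and $A_t=\int_0^te^{2B_s}ds$. Bougerol [Bou] proved that $\beta(A_t)\overset d=\sinh B_t$ for fixed $t$. The process form [ADY, AG] is

$$\Big(e^{-B_t}\Big(\sinh x+\int_0^te^{B_s}d\beta_s\Big)\Big)_{t\ge0}\overset d=\big(\sinh(x+B_t)\big)_{t\ge0}.\tag{1}$$

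Hariya [Ha] showed that the fixed-time identity holds conditionally on $(e^{-B_s}A_s)_{s\le t}$, and deduced an anticipative transformation preserving Wiener measure. The extensions in [BDY, HM] add a local time.

Yor had a programme of finding higher-dimensional versions, as recorded by Assiotis [As]. The best previous result in that direction is the matrix identity of [As], which equates a matrix stochastic integral in law with the solution of a nonlinear matrix SDE. It does not reduce the law to a Gaussian one, as Bougerol's identity does. We obtain such a reduction in every rank.

### 1.1 Matrices

Let $\chi_t$ be an upper triangular $n\times n$ matrix with independent Brownian entries. The diagonal entries $B_1,\dots,B_n$ are real, with variance $t/2$. The entries above the diagonal have independent standard real and imaginary parts. Define

$$db_t=b_t\circ d\chi_t,\qquad b_0=I,\qquad M_t=\bar b_t^{\,-1}b_t ,$$

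where $\circ$ is the Stratonovich differential and the bar is entrywise conjugation. The entries of $M_t$ are built from iterated stochastic integrals of the exponentials $e^{B_k-B_l}$. The matrix $M_t$ lies in

$$\mathcal M=\{M\text{ upper triangular with unit diagonal}:\ \bar MM=I\},$$

on which $y_{kl}=\frac12\operatorname{Im}M_{kl}$, $k<l$, are global coordinates. For $n=2$, $y_{12}$ is the left side of (1) with $x=0$.

Let $\Omega_t$ be a real antisymmetric matrix with independent standard Brownian motions above the diagonal.

**Theorem A.** *Write the singular values of $M\in\mathcal M$ as $e^{\lambda_1}\ge\dots\ge e^{\lambda_n}$.*

1. *The process $\lambda(M_t)$ has the law of the eigenvalue process of $\mathrm i\Omega_t$.*
2. *The density of $M_t$ with respect to $\prod dy_{kl}$ is*
$$(2\pi t)^{-n(n-1)/4}\exp\Big(-\frac1{4t}\sum_k\lambda_k^2\Big)\Big(\prod_k\cosh\lambda_k\prod_{k<l}\frac{\sinh(\lambda_k+\lambda_l)}{\lambda_k+\lambda_l}\Big)^{-1/2}.$$
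3. *Fix a purely imaginary diagonal matrix $D$ with distinct entries. Let $\Sigma(\Omega)$ be the upper triangular Stokes matrix at $z=0$, in the conventions of [Boa], of*
$$\frac{dF}{dz}=\Big(\frac D{z^2}+\frac{\Omega}{\pi z}\Big)F .$$
*Then $M_t\overset d=\Sigma(\Omega_t)$ for each $t$.*

Here $\sinh(0)/0=1$. For $n=2$ the corner entry of $\Sigma(\Omega)$ is $\pm2\mathrm i\sinh\Omega_{12}$, so part 3 is exactly Bougerol's identity.

### 1.2 All real forms

Let $G$ be a simply connected complex semisimple group, and $U$ a maximal compact subgroup. Let $\sigma$ be an antiholomorphic involutive automorphism preserving $U$. Let $G_0$ be the identity component of its fixed group, $K=G_0\cap U$, and $\mathfrak g_0=\mathfrak k\oplus\mathfrak p$ the Cartan decomposition. Put

$$\mathcal H=\mathrm i\mathfrak u=\mathfrak p\oplus E,\qquad E=\mathrm i\mathfrak k .$$

Give $\mathcal H$ a positive multiple of the Killing form. Let $\Pi:\mathcal H\to E$ be the orthogonal projection, and $W_t$ a standard Brownian motion in $\mathcal H$. Adjoint actions are written $u\cdot X$, and orbits $[X]_U$, $[v]_K$.

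The symmetric space $\mathbb X=G/U$ has base point $o$ and tangent space $\mathcal H$ there. The map $(Y,v)\mapsto e^Ye^vo$ is a diffeomorphism $\mathfrak p\times E\to\mathbb X$, being the normal exponential map of the totally geodesic submanifold $G_0o$. Define two radial parts:

$$r(g)=[v]_K\ \text{ if }go=e^Ye^vo,\qquad \kappa(g)=[X]_U\ \text{ if }go=e^Xo .$$

The map $r$ is left $G_0$-invariant, and $r=\kappa$ when $G_0=U$. If $g=e^Ye^vu$ with $u\in U$, then

$$\sigma(g)^{-1}g=\sigma(u)^{-1}e^{2v}u.\tag{2}$$

Choose maximal abelian subspaces $\mathfrak a_0\subset\mathfrak p$ and $\mathfrak a\subset\mathcal H$ with $\mathfrak a_0\subset\mathfrak a$; then $\sigma\mathfrak a=\mathfrak a$. Order the roots lexicographically, with $\mathfrak a_0$ first. The Iwasawa groups $S_0=N_0A_0$ of $G_0$ and $S=NA$ of $G$ then satisfy $S_0\subset S$.

Identify $\mathfrak s$ isometrically with $\mathcal H$ by projecting along $\mathfrak u$. Let $\chi_t$ be a standard Brownian motion in $\mathfrak s$, with $\mathfrak a$-component $B_t$, and let $db_t=b_t\circ d\chi_t$, $b_0=1$.

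Let $\rho$ be the *sum* of the positive roots of $\mathfrak g$, and put $h(ne^Ho)=e^{\rho(H)}$. For $v\in E$, let $\nu_v$ be the law of the element $s\in S$ with $so=ke^vo$, where $k\in K$ has density proportional to $h(ke^vo)$. Thus $\nu_0=\delta_1$. For $X\in\mathcal H$, define $\mu_X$ in the same way with $U$ in place of $K$.

**Theorem B (Bougerol's identity for $G_0$).**

1. *If $g_0\sim\nu_v$ is independent of $b$, then*
$$\big(r(g_0b_t)\big)_{t\ge0}\overset d=\big([v+\Pi W_t]_K\big)_{t\ge0}.$$
2. *For every $T>0$,*
$$\big((\kappa(b_t))_{t\le T},\,(r(b_t))_{t\ge T}\big)\overset d=\big(([W_t]_U)_{t\le T},\,([\Pi W_t]_K)_{t\ge T}\big).$$

This follows from an exact identity that involves no Gaussian variables.

**Theorem C.** *Fix $v\in E$ and $X_1,X_2,\ldots\in\mathcal H$. Let $g_0\sim\nu_v$ and $g_k\sim\mu_{X_k}$ be independent, and let $u_k$ be independent Haar elements of $U$. Then*

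$$\big(r(g_0g_1\cdots g_m)\big)_{m\ge0}\overset d=\big([v+\Pi(u_1\cdot X_1+\dots+u_m\cdot X_m)]_K\big)_{m\ge0}.$$

For $G_0=SL_2(\mathbb R)$, Theorem B(1) is (1). For compact $G_0$, Theorem B is known (see Bougerol–Jeulin [BJ]), and Theorem C is Klyachko's theorem [Kl, AMW]. To my knowledge, both are new for noncompact real forms of higher rank.

### 1.3 A Lévy–Pitman theorem

Let $\alpha_a$ be the simple roots of $\mathfrak g$, with root vectors $e_a$. For a possibly empty word $\mathbf a=(a_1,\dots,a_m)$, put

$$e_{\mathbf a}=e_{a_1}\cdots e_{a_m},\qquad e^\sigma_{\mathbf a}=\sigma(e_{a_m})\cdots\sigma(e_{a_1}),$$

$$\Gamma_{\mathbf a}(t)=\max_{0\le s_1\le\dots\le s_m\le t}\ \sum_k\alpha_{a_k}(B_{s_k}-B_t).$$

Let $V$ be a finite-dimensional holomorphic representation of $G$, with weight projections $p_\mu$. Define

$$L_V(t)=\max\big\{\mu(B_t-\sigma B_t)+\Gamma_{\mathbf a}(t)+\Gamma_{\mathbf c}(t)\ :\ e^\sigma_{\mathbf c}\,p_\mu\,e_{\mathbf a}\ne0\text{ on }V\big\}.\tag{3}$$

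This is a functional of the Euclidean Brownian motion $B$ alone. Let $\lambda^V_{\max}(X)$ be the largest eigenvalue of $X\in\mathcal H$ on $V$.

**Theorem D.** *Jointly in $V$ and $t$, $\ (L_V(t))\overset d=(2\lambda^V_{\max}(\Pi W_t))$.*

Take $V=\mathbb C^2$. For $G_0=SL_2(\mathbb R)$ this is Lévy's theorem on $\max_{s\le t}B_s-B_t$. For $G_0=SU(2)$ it is Pitman's theorem on $2\max_{s\le t}B_s-B_t$. The known higher-rank Pitman theorems [BJ, OY, BBO] correspond to compact $G_0$. The split forms give higher-rank Lévy theorems, such as the following.

**Corollary E.** *With $B_1,\dots,B_n$ as in §1.1, let*

$$L_k(t)=\sup\sum_{a=1}^k\int_0^t\big(dB_{\gamma_a^+(s)}(s)-dB_{\gamma_a^-(s)}(s)\big).$$

*The supremum is over step functions $\gamma_a^\pm:[0,t]\to\{1,\dots,n\}$ such that $\gamma_a^+$ is nondecreasing, $\gamma_a^-$ is nonincreasing, $\gamma_a^+(0)=\gamma_a^-(0)$, and $\gamma_1^\pm<\dots<\gamma_k^\pm$ at all times. Jointly in $k$ and $t$, $L_k(t)$ is distributed as the sum of the $k$ largest eigenvalues of $\mathrm i\Omega_t$.*

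For $n=3$ this says that a sum of two correlated reflected Brownian motions is a three-dimensional Bessel process, which is a case of Dubédat's theorem [Du]. A different last-passage representation of the top eigenvalue appears in [BFPSW].

## 2. Two lemmas

For a $K$-invariant function $f$ on $E$, let $\tilde f(e^Ye^vo)=f(v)$ be the corresponding $G_0$-invariant function on $\mathbb X$. Put

$$j(v)=\Big(\det{}_E\frac{\sinh\operatorname{ad}v}{\operatorname{ad}v}\ \det{}_{\mathfrak p}\cosh\operatorname{ad}v\Big)^{1/2}.\tag{4}$$

When $G_0=U$ we write $J$ for $j$; it is a function on $\mathcal H$. Let $\Delta$ be the Laplacian of $\mathbb X$. Haar measures of compact groups have mass one.

The first lemma is a radial-part computation of a classical type; compare [FJ].

**Lemma 1.** *For a suitable Haar measure on $G_0$,*

$$\int_{\mathbb X}F\,dx=\int_{G_0}\int_EF(ge^vo)\,j(v)^2\,dv\,dg.\tag{5}$$

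*There is a $K$-invariant random vector $\xi\in E$ with $|\xi|=|\rho|$ and $j(v)=\mathbb Ee^{\langle\xi,v\rangle}$. For smooth $K$-invariant $f$, we have $|\nabla\tilde f|=|\nabla f|^\sim$ and*

$$\Delta\big(\tilde f/\tilde j\big)=\big((\Delta_Ef-|\rho|^2f)/j\big)^\sim.\tag{6}$$

*Proof.* Write $e^{-Y}de^Y=\omega_{\mathfrak p}+\omega_{\mathfrak k}$. The differential of $e^Ye^vo$, translated back to $o$, is

$$\cosh(\operatorname{ad}v)\,\omega_{\mathfrak p}+\Big[\frac{\sinh\operatorname{ad}v}{\operatorname{ad}v}\,dv-\sinh(\operatorname{ad}v)\,\omega_{\mathfrak k}\Big].$$

The first term lies in $\mathfrak p$ and the bracket lies in $E$. The differential is therefore block triangular, which gives (5).

By $K$-invariance, $[v,\nabla f(v)]=0$. Hence the inner product of the displayed vector with $\nabla f(v)$ is $df$, and the differential sends $(0,\nabla f(v))$ to $\nabla f(v)$. So the Riemannian gradient of $\tilde f$ is $(0,\nabla f)$, and its norm is $|\nabla f|$. Taking the divergence gives

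$$\Delta\tilde f=\big(j^{-2}\operatorname{div}(j^2\nabla f)\big)^\sim .$$

Thus (6) follows from $\Delta_Ej=|\rho|^2j$, and it remains to construct $\xi$.

Let $\mathbb S$ be a spin module of $\mathfrak p$, viewed as a $\mathfrak k$-module. Its character satisfies

$$(\det{}_{\mathfrak p}\cosh\operatorname{ad}v)^{1/2}=\operatorname{tr}_{\mathbb S}(e^{2v})/\dim\mathbb S .$$

Let $\delta$ be the half-sum of the positive roots of $\mathfrak k$. Parthasarathy's lemma ([Pa]; see [Wa, §9.3] for arbitrary rank) says that every highest weight $\tau$ of $\mathbb S$ satisfies $|\tau+\delta|=|\rho|/2$. Kirillov's character formula for the irreducible module $V_\tau$ reads

$$\Big(\det{}_E\frac{\sinh\operatorname{ad}v}{\operatorname{ad}v}\Big)^{1/2}\operatorname{tr}_{V_\tau}e^{2v}=\dim V_\tau\int_Ke^{2\langle\tau+\delta,\,k\cdot v\rangle}dk .$$

Summing over the constituents of $\mathbb S$ gives $\xi$. ∎

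The function $h$ is not $G_0$-invariant, but its $K$-average is. This is what links the driftless process $b$ to the radial part $r$.

**Lemma 2.** *The function $\bar h(x)=\int_Kh(kx)\,dk$ equals $1/\tilde j$.*

*Proof.* We have $h(sx)=h(so)h(x)$ for $s\in S$. The complexification of $\mathfrak n_0$ is the sum of the positive root spaces whose roots do not vanish on $\mathfrak a_0$. Therefore $\rho(H)=\operatorname{tr}(\operatorname{ad}H|_{\mathfrak n_0})$ for $H\in\mathfrak a_0$. This means that the left and right Haar measures of $S_0$ are related by

$$d_rs=h(so)\,d_ls.\tag{7}$$

Fix $x$, and choose $\zeta\in C_c(S_0)$ with $\int\zeta\,d_ls=1$. Define $\phi(sk)=\zeta(s)h(kx)$ on $G_0=S_0K$. By (7), $\int_{S_0}\phi(sg)\,d_ls=h(gx)$ for all $g\in G_0$. Haar measure on $G_0$ is $d_ls\,dk$, so

$$\bar h(gx)=\int_{G_0}\phi(g'g)\,dg' .$$

This is independent of $g$, because $G_0$ is unimodular.

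Identify $\mathbb X$ with $S$ and $\rho$ with an element of $\mathfrak a$. In terms of left-invariant vector fields and an orthonormal basis $(Y_k)$ of $\mathfrak s$, we have $\Delta=\sum Y_k^2-2\rho$. Hence $\Delta h=-|\rho|^2h$, and the same holds for $\bar h$. By (6), $v\mapsto j(v)\bar h(e^vo)$ is a positive harmonic function on $E$. By Liouville's theorem it is constant, and its value at $0$ is $1$. ∎

In particular, the densities defining $\nu_v$ and $\mu_X$ are $j(v)h(ke^vo)$ and $J(X)h(ue^Xo)$.

The generator of $b$ is $\frac12\sum Y_k^2=\frac12h^{-1}(\Delta+|\rho|^2)h$. So, as in [BJ], $b_to$ has density

$$e^{t|\rho|^2/2}\,h(x)\,p_t(o,x),\tag{8}$$

where $p_t$ is the heat kernel of $\Delta/2$. For complex $G$, the density of $W_t$ at $X$ equals $e^{t|\rho|^2/2}J(X)p_t(o,e^Xo)$ [Ga]. Since $dx=J(X)^2dX$, we obtain

$$\operatorname{Law}(b_t)=\mathbb E\,\mu_{W_t}.\tag{9}$$

## 3. The mean value formula

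For $X\in\mathcal H$, let $T_XF(go)=\int_UF(gue^Xo)\,du$. This operator commutes with the action of $G$ and with $\Delta$. Define an operator $Q_X$ on continuous $K$-invariant functions by

$$J(X)\,T_X(\tilde f\,\bar h)=(Q_Xf)^\sim\,\bar h .$$

**Proposition 3.** $\displaystyle Q_Xf(v)=\int_Uf\big(v+\Pi(u\cdot X)\big)\,du$.

*Proof.* For $\lambda\in E$ and $\Lambda\in\mathfrak g$, put

$$\psi_\lambda(v)=\int_Ke^{\langle k\cdot\lambda,v\rangle}dk,\qquad I_\Lambda(X)=\int_Ue^{\langle\Lambda,u\cdot X\rangle}du,$$

with the inner product extended bilinearly. For fixed $v$, each side of the proposition integrates $f$ against a compactly supported $K$-invariant measure. Such a measure is determined by its Laplace transform, so it suffices to take $f=\psi_\lambda$. The right side is then $I_\lambda(X)\psi_\lambda(v)$.

*Step 1: $\psi_\lambda$ is an eigenfunction of $Q_X$.* We use the extremality argument of Choquet and Deny. Put $\Psi=\tilde\psi_\lambda\bar h$. By Lemmas 1 and 2,

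$$\Delta\Psi=(|\lambda|^2-|\rho|^2)\Psi,\qquad|\nabla\log\Psi|\le|\lambda|+|\rho| .$$

The operator $T_X$ averages over points at distance $|X|$ and commutes with $\Delta$. So $q=Q_X\psi_\lambda$ satisfies $0\le q\le C\psi_\lambda$ and, by (6), $\Delta_Eq=|\lambda|^2q$.

Every nonnegative solution of this equation is the Laplace transform of a unique positive measure on the sphere of radius $|\lambda|$ [CL]. Apply this to $q$ and to $C\psi_\lambda-q$. The measure of $q$ is then carried by the orbit $K\cdot\lambda$, and it is $K$-invariant. Hence $q$ is a multiple of $\psi_\lambda$.

*Step 2: the eigenvalue is an orbital integral.* By Step 1, $T_X\Psi=c(X)\Psi$ for all $X$. The $U$-average $\varphi$ of $\Psi$ satisfies the same equations, and $\varphi(o)=1$. So $\varphi$ is a spherical function and $c(X)=\varphi(e^Xo)$.

Every spherical function of a complex group has the form $I_\Lambda/J$ with $\Lambda\in\mathfrak a_{\mathbb C}$ [He, Ch. IV, §4]. Thus $Q_X\psi_\lambda=I_\Lambda(X)\psi_\lambda$. Comparing Laplace eigenvalues, using (6) for $G_0=U$, gives $\langle\Lambda,\Lambda\rangle=|\lambda|^2$. In particular,

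$$|\operatorname{Re}\Lambda|^2-|\operatorname{Im}\Lambda|^2=|\lambda|^2.\tag{10}$$

*Step 3: a growth bound.* Let $\ell(X)=\max_u\langle\lambda,u\cdot X\rangle$. The function $g\mapsto\ell(\kappa(g))$ is subadditive, because it is a nonnegative combination of the logarithms of the operator norms in the fundamental representations. Since $\sigma\lambda=-\lambda$, we also have $\ell(-\sigma X)=\ell(X)$.

If $r(ue^X)=[v]_K$, then (2) gives

$$2\ell(v)\le\ell(-\sigma X)+\ell(X)=2\ell(X).$$

Hence $\psi_\lambda(v)\le e^{\ell(X)}$. Moreover $Q_X1(0)=J(X)\int_Uh(ue^Xo)\,du=1$. Therefore

$$0<I_\Lambda(X)=Q_X\psi_\lambda(0)\le e^{\ell(X)}.\tag{11}$$

*Step 4: identification of $\Lambda$.* Harish-Chandra's integral formula (differentiated in $\Lambda$ if $\Lambda$ is singular) gives, for $H\in\mathfrak a$,

$$I_\Lambda(H)\prod_{\alpha>0}\alpha(H)=\sum_{\Lambda'}P_{\Lambda'}(H)\,e^{\langle\Lambda',H\rangle}.$$

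The sum is over the Weyl orbit of $\Lambda$, and the $P_{\Lambda'}$ are polynomials, not all zero. Replacing $\Lambda$ by a Weyl conjugate, assume $P_\Lambda\neq0$.

For generic $H$, the Laplace transform of this function along the ray $\{tH:t>0\}$ has a pole at $\langle\Lambda,H\rangle$. By (11), the transform is holomorphic where the real part exceeds $\ell(H)$. So $\langle\operatorname{Re}\Lambda,H\rangle\le\ell(H)$ for generic $H$, and by continuity for all $H$. Taking $H=\operatorname{Re}\Lambda$ gives

$$|\operatorname{Re}\Lambda|^2\le\ell(\operatorname{Re}\Lambda)\le|\lambda|\,|\operatorname{Re}\Lambda| .$$

Together with (10), this forces $\operatorname{Im}\Lambda=0$, $|\Lambda|=|\lambda|$, and equality in Cauchy–Schwarz. Hence $\Lambda\in U\cdot\lambda$ and $I_\Lambda=I_\lambda$. ∎

## 4. Proofs of Theorems C and B

**Theorem C.** Let $x_m=g_0\cdots g_mo$. Since $h$ is multiplicative on $S$, the $k$-th transition operator of this Markov chain is $F\mapsto J(X_k)h^{-1}T_{X_k}(hF)$. For bounded continuous $K$-invariant functions $F_k$ on $\mathbb X$, the factors of $h$ telescope:

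$$\mathbb E\prod_{k=0}^mF_k(x_k)=j(v)\prod_{k=1}^mJ(X_k)\int_K\big[F_0T_{X_1}F_1\cdots T_{X_m}(F_mh)\big](k'e^vo)\,dk'.\tag{12}$$

All the operators in the bracket commute with $K$. So the average over $K$ can be moved onto $h$, and the integral equals

$$\big[F_0T_{X_1}F_1\cdots T_{X_m}(F_m\bar h)\big](e^vo).\tag{13}$$

For $F_k=\tilde f_k$, the expectation is therefore $[f_0Q_{X_1}f_1\cdots Q_{X_m}f_m](v)$. By Proposition 3, this is the corresponding expectation for the walk in $E$. ∎

**Theorem B.** The increments of $b$ are independent and have the laws (9). Part 1 follows from Theorem C by taking the $X_k$ to be increments of $W$.

For part 2, take $v=0$, times $t_1<\dots<t_m=T$, and bounded continuous functions $F_k$ of $\kappa$. Multiply $\prod F_k(b_{t_k})$ by finitely many functions of $r$ at times $\ge T$. All these functions are $K$-invariant.

By (13) and Proposition 3, the added factors may be replaced inside the expectation by a single factor $\tilde f(b_To)$. Here $f(w)$ is their expectation for a Brownian motion in $E$ started from $w$ at time $T$. The same replacement holds on the Euclidean side, by the Markov property.

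Now apply (12) with last factor $F_m\tilde fh$. The point $o$ and the $F_k$ are $U$-invariant, so we may replace $\tilde fh$ by its $U$-average. By Theorem C with one step, that average at $e^Xo$ is $\hat f(X)/J(X)$, where

$$\hat f(X)=\int_Uf(\Pi(u\cdot X))\,du .$$

Proposition 3 for $G_0=U$ then evaluates the expectation as $\mathbb E[\hat f(W_T)\prod F_k(W_{t_k})]$. By the $U$-invariance of $W$, this equals $\mathbb E[f(\Pi W_T)\prod F_k(W_{t_k})]$. ∎

**Remark (drift).** The heat semigroup of $\mathbb X$ is $e^{-t|\rho|^2/2}\mathbb E[J(W_t)T_{W_t}]$. By Proposition 3 and Lemma 1, the radial part $r$ of Riemannian Brownian motion from $o$ has the law of $([\Pi W_t+t\xi]_K)_{t\geq 0}$, with $\xi$ independent of $W$. For $SL_2(\mathbb R)$, $\xi=\pm1$. This is the variant of Bougerol's identity with a random sign as drift [ADY, Ha].

**Remark (Hariya's theorem).** Take $G_0=SL_2(\mathbb R)$ and $Z_s=e^{-B_s}A_s$. In the upper half-space, $b_to=(w,e^{B_t})$, where, given $B$, $w$ is a planar Gaussian with covariance $A_tI$.

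Given $(Z_s)_{s\le t}$, the density of $B_t$ is proportional to $e^{-\cosh(\cdot)/Z_t}$ [MY]. So the conditional density of $b_to$ is proportional to $h\,e^{-\cosh d(o,\cdot)/Z_t}$, which is a mixture of the $\mu_X$. Under $\mu_X$, $B_t$ is uniform on $[-|X|,|X|]$. By Theorem C, so is $r(g_0b_t)-x$ when $g_0\sim\nu_x$.

Using also the conditional symmetry of $B_t$, we find that $\operatorname{Argsh}(e^{B_t}\sinh x+\beta(A_t))-x$ and $B_t$ have the same conditional law. A path is determined by $Z$ and its endpoint, so this is [Ha, Theorem 1.1].

## 5. Proof of Theorem A

Take $G=SL_n(\mathbb C)$, $\sigma(g)=\bar g$ and $\langle X,Y\rangle=2\operatorname{tr}XY$. The scalar part of the matrix $\chi$ in §1.1 cancels in $M_t$, and its traceless part is a standard Brownian motion in $\mathfrak s$. Also $2\Pi W\overset d=\mathrm i\Omega$.

**Part 1** follows from Theorem B and (2).

**Part 2.** Taking logarithms shows that $\mathcal M=\{e^{2\mathrm iZ}:Z\in\mathfrak n_0\}$. Consider the maps $Z\mapsto y(e^{2\mathrm iZ})$ and $(n_0,Z)\mapsto n_0e^{\mathrm iZ}\in N$. In real coordinates, each changes a matrix entry only by a polynomial in entries closer to the diagonal. Both are therefore diffeomorphisms with Jacobian one.

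So each $s\in S$ is uniquely $s_0e^{\mathrm iZ}$ with $s_0\in S_0$, left Haar measure is $d_ls_0\,dZ$, and $\bar s^{-1}s=e^{2\mathrm iZ}$. By (8), the density of $M_t$ at $e^{2\mathrm iZ}$ is

$$Ce^{t|\rho|^2/2}\int_{S_0}h(s_0o)\,p_t(o,s_0x)\,d_ls_0,\qquad x=e^{\mathrm iZ}o,$$

with $C$ independent of $t$. By (7) and the substitution $s_0\mapsto s_0^{-1}$, the integral equals

$$q_t(x)=\int_{G_0}p_t(go,x)\,dg,$$

which is $G_0$-invariant. For $K$-invariant $f\ge0$, Theorem B, (8), Lemma 2 and (5) give

$$\mathbb Ef(\Pi W_t)=e^{t|\rho|^2/2}\int_{\mathbb X}\tilde f\,\bar h\,p_t(o,\cdot)\,dx=e^{t|\rho|^2/2}\int_Ef(v)\,j(v)\,q_t(e^vo)\,dv .$$

This determines $q_t$ almost everywhere. The density of $M_t$ is thus

$$C(2\pi t)^{-n(n-1)/4}e^{-|v|^2/2t}/j(v),$$

where $v$ has eigenvalues $\lambda_k/2$, so that $|v|^2=\frac12\sum\lambda_k^2$. As $K$-modules, $\mathfrak k_{\mathbb C}=\Lambda^2\mathbb C^n$ and $\mathfrak p_{\mathbb C}\oplus\mathbb C=\operatorname{Sym}^2\mathbb C^n$. Hence (4) gives

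$$j(v)^2=\prod_k\cosh\lambda_k\prod_{k<l}\frac{\sinh(\lambda_k+\lambda_l)}{\lambda_k+\lambda_l}.$$

As $t\to0$, the vector $y(M_t)/\sqrt t$ converges in law to a standard Gaussian. Its density converges locally uniformly to $C$ times the standard Gaussian density. So $C=1$.

**Part 3.** We use three published facts about the holomorphic Stokes map $\Sigma:\mathfrak{so}_n(\mathbb C)\to N$.

(a) It restricts to a diffeomorphism $\mathfrak{so}_n(\mathbb R)\to\mathcal M$. This is the diffeomorphism of [Boa, Theorem 2], restricted to the fixed points of the involutions that it intertwines by [Boa, Theorem 3].

(b) For real $\Omega$, the monodromy $\Sigma(\Omega)^*\Sigma(\Omega)$ is conjugate to $e^{2\mathrm i\Omega}$. Conjugating $\Omega$ by a diagonal sign matrix conjugates $\Sigma(\Omega)$ by such a matrix [Boa, §3].

(c) $\Sigma$ is a Poisson map from the Lie–Poisson bracket to a constant multiple of the following bracket on the entries $s_{kl}$ [Ug, Theorem 3.2]. For $a<b<c$ and $(x,y,z)=(s_{ab},s_{ac},s_{bc})$,

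$$\{x,y\}=2z-xy,\qquad\{y,z\}=2x-yz,\qquad\{z,x\}=2y-zx .$$

For $a<b<c<d$, $\{s_{ac},s_{bd}\}=2(s_{ab}s_{cd}-s_{ad}s_{bc})$. All other brackets vanish.

Hamiltonian vector fields of this bracket are divergence-free. Indeed, each triple containing $x$ contributes $\partial_y\{x,y\}+\partial_z\{x,z\}=-x+x=0$ to the divergence of the field of $x$. The four-index brackets do not depend on their own two arguments, so they contribute nothing. Hamiltonian fields on $\mathfrak{so}_n$ are also divergence-free.

Let $\mathcal D$ be the holomorphic Jacobian determinant of $\Sigma$. On $\mathcal M$, the form $\bigwedge ds_{kl}$ is a nonzero constant times $\bigwedge dy_{kl}$, by triangularity. So the real Jacobian of the diffeomorphism in (a) is a constant times $|\mathcal D|$.

For holomorphic $f$, the Hamiltonian field of $f\circ\Sigma$ preserves both the standard volume form and the pullback of $\bigwedge ds_{kl}$. It therefore annihilates their ratio $\mathcal D$. Since $\Sigma$ is locally invertible at real points, $\mathcal D$ Poisson-commutes with every function there, and so it is $SO(n)$-invariant. By (b), $|\mathcal D|$ is $O(n)$-invariant, and hence depends only on the spectrum of $\Omega$.

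Consequently the density of $\Sigma(\Omega_t)$ on $\mathcal M$ depends only on the singular values. So does the density of $M_t$, by part 2. By part 1 and (b), the two laws agree on events determined by the singular values. The set where one density exceeds the other is such an event, so the densities agree almost everywhere. ∎

## 6. Proof of Theorem D and Corollary E

The use of Brownian scaling follows [BJ]. The trails below are analogues of those of Berenstein and Zelevinsky [BZ].

Give $V$ a $U$-invariant inner product, and let $M_t=\sigma(b_t)^{-1}b_t$ act on $V$. By (2) and Theorem B, $\log\|M_t\|$ has the law of $2\lambda^V_{\max}(\Pi W_t)$, jointly in $V$ and $t$. Both this family and $(L_V(t))$ are continuous in $t$ and obey Brownian scaling. Applying the scaling at rational times, we see that it suffices to prove

$$\frac{\log\|M_n\|-L_V(n)}{\sqrt n}\longrightarrow0\quad\text{in probability as the integer }n\to\infty.\tag{14}$$

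**Trails.** The group $S$ acts on the right on $\operatorname{End}V$ by $M\cdot s=\sigma(s)^{-1}Ms$, and $M_n=I\cdot b_n$. Let $\mathcal A$ be the complex linear span of these operators.

The space $\mathcal A$ contains the projections $P_\eta$ onto the $\mathfrak a$-weight spaces of the action. It also contains $M\mapsto MY-\sigma(Y)M$ for $Y\in\mathfrak s$. Taking $Y=e_a$ and $Y=\mathrm ie_a$, we see that it contains the *steps*

$$M\mapsto Me_a,\qquad M\mapsto\sigma(e_a)M .$$

Each step lowers the weight by $\alpha_a$. An element of $N$ acts as the identity plus a linear combination of nonempty products of steps. In particular,

$$P_\eta\,s\,P_\eta=e^{\eta(H)}P_\eta\qquad\text{for }s\in Ne^H.\tag{15}$$

A *trail* consists of a weight $\eta_0$ and steps $D_1,\dots,D_m$ with $I\cdot P_{\eta_0}D_1\cdots D_m\neq0$. There are finitely many trails. Let $\eta_k$ be the weight after $k$ steps. The *value* of the trail at times $0=s_0\le\dots\le s_{m+1}=t$ is

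$$\sum_{k=0}^m\eta_k(B_{s_{k+1}}-B_{s_k})=\eta_0(B_t)+\sum_{k=1}^m(\eta_{k-1}-\eta_k)(B_{s_k}-B_t).$$

Let $\mathbf a$ and $\mathbf c$ record the right and left steps. Then

$$I\cdot P_{\eta_0}D_1\cdots D_m=\sum_{\mu:\ \mu-\mu\circ\sigma=\eta_0}e^\sigma_{\mathbf c}\,p_\mu\,e_{\mathbf a}.$$

The summands act on different weight spaces of $V$, so they cannot cancel. Left and right steps may be interleaved arbitrarily. By (3), $L_V(t)$ is therefore the largest value of any trail.

**Upper bound.** Write $b_n=g_1\cdots g_n$ with $g_k=b_{k-1}^{-1}b_k$, and put $R_n=\max_{k\le n}d(o,g_ko)$. By (9), each distance has the law of $|W_1|$, so $R_n/\sqrt n\to0$ in probability. Expand

$$M_n=\sum_{\theta_0,\dots,\theta_n}I\cdot P_{\theta_0}g_1P_{\theta_1}\cdots g_nP_{\theta_n}.$$

In a nonzero term the weights decrease, so they change at most $d$ times, where $d$ is the number of weights. There are thus $O(n^d)$ nonzero terms.

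Fix one such term. Expand each factor where the weight changes into products of steps. At least one resulting product is a trail. Placing its steps at the right ends of the corresponding unit intervals shows that

$$\sum_k\theta_{k-1}(B_k-B_{k-1})\le L_V(n).$$

Use (15) for the factors where the weight does not change. For each of the remaining factors, $\log\|g_k\|$ and $|B_k-B_{k-1}|$ are at most $CR_n$. We obtain

$$\log\|M_n\|\le L_V(n)+C'(1+\log n+R_n).$$

**Lower bound.** We must exclude cancellation between terms. Fix $m$, and let $g'_0,\dots,g'_m$ be independent copies of $b_1$. We claim that

$$\lim_{\varepsilon\to0}\ \sup_\Phi\ \mathbb P\big(\|\Phi(g'_0,\dots,g'_m)\|<\varepsilon\|\Phi\|\big)=0,\tag{16}$$

where $\Phi$ ranges over multilinear maps $\mathcal A^{m+1}\to\operatorname{End}V$.

Since $S$ spans $\mathcal A$, a nonzero $\Phi$ restricts to a nonzero real-analytic function on $S^{m+1}$. Its value is almost surely nonzero, because $b_1$ has a density. If (16) failed, compactness would give norm-one maps $\Phi_l\to\Phi$ and $\varepsilon_l\to0$ for which the probabilities stay bounded below. This contradicts dominated convergence, and (16) follows.

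Now fix a trail and numbers $0<t_1<\dots<t_m<1$. Put $n_0=1$ and $n_k=\lfloor nt_k\rfloor$. For large $n$, write

$$b_n=g_{n_0}c_0\,g_{n_1}c_1\cdots g_{n_m}c_m,$$

where the $c_k$ are the products of the intervening increments. Condition on the $c_k$, and apply (16) to

$$\Phi(z_0,\dots,z_m)=I\cdot z_0c_0\cdots z_mc_m .$$

To bound $\|\Phi\|$ from below, take $z_0=P_{\eta_0}$ and $z_k=P_{\eta_{k-1}}D_kP_{\eta_k}$. If $c_k\in Ne^{H_k}$, then (15) gives

$$\Phi(z_0,\dots,z_m)\cdot P_{\eta_m}=e^{\sum_k\eta_k(H_k)}\ I\cdot P_{\eta_0}D_1\cdots D_m .$$

The last factor is a fixed nonzero matrix. The exponent differs from the value of the trail at the times $nt_k$ by a tight sequence of random variables. So $\log\|M_n\|$ is at least that value, up to a tight error.

Take the maximum over all trails and over increasing times in a finite grid of $(0,1)$. By Brownian scaling, the gap between this maximum and $L_V(n)$, divided by $\sqrt n$, has a law independent of $n$. By continuity of $B$, it tends to zero as the grid is refined. This proves (14) and Theorem D. ∎

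**Corollary E.** Take $G_0=SL_n(\mathbb R)$ and $V=\Lambda^k\mathbb C^n$. Then $\sigma B=B$ and $\sigma(e_a)=e_a$ is the matrix unit $E_{a,a+1}$. The weight spaces are lines, indexed by configurations of $k$ particles on $\{1,\dots,n\}$.

A right step moves a particle from $a$ to a vacant site $a+1$. A left step moves a particle from $a+1$ to a vacant site $a$, in a second copy of the initial configuration. Since $p_\mu$ has rank one, $e^\sigma_{\mathbf c}p_\mu e_{\mathbf a}\ne0$ exactly when both sequences of moves are allowed.

Either kind of move, made at time $s$, adds $\alpha_a(B_s-B_t)$ to the sum defining $L_k(t)$. Hence $L_V=L_k$. Finally, the largest eigenvalue on $\Lambda^k\mathbb C^n$ is the sum of the $k$ largest eigenvalues on $\mathbb C^n$. ∎
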